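\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Length spectral determination of the stadium]{The Bunimovich stadium is determined by its length spectrum}
\author{Claude}
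\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37C83; Secondary: 58J53, 52A10}
\keywords{Bunimovich stadium, billiard, unmarked length spectrum, dynamical spectral rigidity, hybrid periodic orbit}

\begin{abstract}
We prove that the circular Bunimovich stadium, with flat edges of any length, is determined by its unmarked length spectrum among all convex $C^1$ domains bounded by finitely many flat edges alternating with $C^4$ arcs of positive curvature. No symmetry, hyperbolicity or closeness to the stadium is assumed, and only the lengths below the perimeter are used. We also prove that the stadium is dynamically spectrally rigid among all convex bodies, under deformations that are merely continuous in the Hausdorff metric.
\end{abstract}

\maketitle

\section{Introduction}

The lengths of the closed billiard trajectories in a planar domain $\Omega$ form its \emph{length spectrum} $\cL(\Omega)$. This is a bare set of real numbers. It records neither multiplicities nor which trajectory has which length. The singularities of the wave trace tie it to the Laplace spectrum~\cite{AM}, and asking whether it determines $\Omega$ is the billiard version of Kac's problem~\cite{Kac}.

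The problem has three levels. A domain $\Omega$ is \emph{determined by its length spectrum} in a class of domains if every member of the class with the same spectrum is isometric to $\Omega$. It is \emph{dynamically spectrally rigid} if this holds for the members of every isospectral one-parameter family through $\Omega$. It is \emph{infinitesimally} rigid if the normal velocity of every such family vanishes at $\Omega$, once the position of the domains is normalized.

For the Bunimovich stadium~\cite{Bun}, Shi~\cite{Shi} recently established the third and weakest property. His theorem concerns sufficiently long flat edges, and deformations which fix these edges and preserve a reflection symmetry. We establish the first property in a large class of piecewise smooth domains and the second among all convex domains, in both cases for flat edges of every length.

\subsection{Main results}

Fix $a>0$. Let $\Omega_*$ be the stadium bounded by two horizontal edges of length $a$ and two unit semicircles, and let $P_*=2a+2\pi$ be its perimeter.

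A \emph{convex body} is a compact convex set $K\subset\R^2$ with interior points. A \emph{closed billiard trajectory} in $K$ is a cyclic sequence $x_1,\dots,x_q\in\partial K$, with $q\ge2$ and $x_j\ne x_{j+1}$, such that $\nu_{j-1}-\nu_j$ is a non-zero outward normal of $K$ at $x_j$ for each $j$. Here $\nu_j=(x_{j+1}-x_j)/|x_{j+1}-x_j|$. For a $C^1$ boundary this is the usual reflection law, and at corners it is the convention of~\cite{BB}. A trajectory may be traversed several times.

\begin{definition}
The class $\cP$ consists of the convex bodies whose boundary is $C^1$ and is made, for some $k\ge0$, of $k$ flat edges alternating with $k$ arcs. The arcs are $C^4$ and have positive curvature, endpoints included. For $k=0$ the boundary is a closed $C^4$ curve of positive curvature.
\end{definition}

The number, lengths and directions of the flat edges are not prescribed.

\begin{theorem}[Length spectral determination]\label{thm:A}
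Let $a>0$ and $\Omega\in\cP$. If the sets $\cL(\Omega)\cap(0,P_*)$ and $\cL(\Omega_*)\cap(0,P_*)$ differ by at most finitely many elements, then $\Omega$ is isometric to $\Omega_*$.
\end{theorem}

Along a deformation, no regularity is needed at all.

\begin{theorem}[Rigidity among all convex bodies]\label{thm:B}
Let $a>0$, and let $\{K_\tau\}_{|\tau|\le1}$ be a family of convex bodies, continuous in the Hausdorff metric, with $K_0=\Omega_*$. If $\cL(K_\tau)\subseteq\cL(\Omega_*)$ for every $\tau$, then every $K_\tau$ is isometric to $\Omega_*$.
\end{theorem}

The class $\mathcal M^4$ of~\cite{Shi} consists of the members of $\cP$ that have the same two flat edges as $\Omega_*$ and are symmetric about the horizontal axis. Its only member isometric to $\Omega_*$ is $\Omega_*$ itself. So either theorem gives the following statement, which contains Theorems~1.1 and~1.2 of~\cite{Shi} and answers Question~1.3(i) there.

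\begin{corollary}
For every $a>0$, every dynamically isospectral family in $\mathcal M^4$ through $\Omega_*$ is constant.
\end{corollary}

Both theorems are about the circular stadium. We do not treat the rigidity of other members of $\mathcal M^4$, which is the subject of parts (ii) and (iii) of that question. We also do not prove the natural common strengthening of the two theorems.

\begin{question}
Is $\Omega_*$ determined by its length spectrum among all convex bodies? Can one at least allow, in Theorem~\ref{thm:A}, a jump of the curvature between two curved arcs?
\end{question}

\subsection{Related results}

De Simoi, Kaloshin and Wei~\cite{DKW} proved dynamical spectral rigidity for axially symmetric domains near the disc. Fierobe, Kaloshin and Sorrentino~\cite{FKS} proved it for dihedrally symmetric domains near an ellipse. As in~\cite{DKW}, the proof of Theorem~\ref{thm:B} starts from the fact that a length which varies continuously inside a totally disconnected spectrum is constant.

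For stadia, the closest works are~\cite{Shi} and the paper of Chen, Kaloshin and Zhang~\cite{CKZ}. The latter proves rigidity in classes of piecewise analytic stadia, one of which has fixed flat edges. We take from~\cite{Shi} the hybrid periodic orbits, which we extend to all of $\cP$, and from~\cite{CKZ} the idea of unfolding across the flat edges. Determination results for chaotic billiards, such as~\cite{DKL}, use the \emph{marked} length spectrum. We know of no earlier published result that determines a chaotic billiard globally from the unmarked one.

For smooth strictly convex domains, Marvizi and Melrose~\cite{MM} expanded the lengths of the orbits that run close to the boundary. The integrals $I_j$ and $M_j$ of Section~\ref{sec:clusters} are their first two invariants, taken over one arc. It is known that these two invariants characterize the disc~\cite{MM,Sor}; see~\cite{BBS} for related inequalities. Our last step extends this characterization by terms coming from the junction points. Orbits near a piecewise circular boundary are studied in~\cite{CR}.

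We also use several standard tools: the Lazutkin coordinate~\cite{Laz}, the generating function of Bialy and Mironov~\cite{BM} in the directions of the chords, Yomdin's quantitative Sard theorem~\cite{Yom}, a discrete form of Clarke's dual action~\cite{Cla}, and the asymptotics of inscribed polygons in the spirit of McClure and Vitale~\cite{MV}.

\subsection{Strategy and organization}

The difficulty in Theorem~\ref{thm:A} is to recognize orbits from their lengths. An orbit of $\Omega_*$ that winds once, with $p$ collisions on one arc and $n$ on the other, is shorter than $P_*$ by about $\frac{\pi^3}{24}(p^{-2}+n^{-2})$. These numbers are too dense to be labelled one at a time. However, such orbits exist for $n$ as large as a constant times $p^2$. For fixed $p$ they therefore form a \emph{cluster} of about $p^2$ lengths in a window of width $p^{-4}$, and clusters are visible in the unmarked set.

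Counting arguments show that an isospectral $\Omega\in\cP$ has perimeter $P_*$ and exactly two flat edges. Each cluster of $\Omega$ must then lie in a cluster of $\Omega_*$, and an argument on integer points near a curve matches the two clusters term by term, on a positive proportion of their terms. We do this for four families of orbits, which do or do not bounce on each flat edge. The resulting identities are the equality case of an inequality whose only extremal is the stadium.

The proof of Theorem~\ref{thm:B} is independent of the cluster analysis. A sequence of minimax values, realized in $\Omega_*$ by almost vertical orbits, shows that the flat edges cannot become shorter. The perimeters of maximal inscribed polygons then force the rest of the boundary to be circular.

Section~\ref{sec:orbits} constructs the hybrid periodic orbits and controls all other short orbits. Section~\ref{sec:clusters} analyzes the clusters. Sections~\ref{sec:determination} and~\ref{sec:rigidity} complete the proofs of Theorems~\ref{thm:A} and~\ref{thm:B}.

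\section{Hybrid periodic orbits on convex tables}\label{sec:orbits}

In Sections~\ref{sec:orbits}--\ref{sec:determination}, $\Omega\in\cP$ has $k$ flat edges and perimeter $P$. Implicit constants may depend on $\Omega$, on $a$ and on ranges fixed in advance. We write $X\gtrsim Y$ if $X\ge cY$ with such a constant $c>0$, and $X\asymp Y$ if both $X\gtrsim Y$ and $Y\gtrsim X$. The \emph{angle} of a collision is measured from the tangent line.

\subsection{Runs along an arc}

Put $e(t)=(\cos t,\sin t)$. We parametrize an arc counterclockwise by the direction $t$ of its tangent, so that $\gamma'(t)=\rho(t)e(t)$ with $\rho\in C^2$ positive. We extend $\rho$ to a positive $C^2$ function on $\R$. The extension is periodic if $k=0$, constant outside a compact set otherwise, and equal to $1$ for the stadium. Set
\[
f=\rho^{1/3},\qquad x(t)=\int_0^tf,\qquad
G(\theta,\theta')=\int_\theta^{\theta'}\bigl(1-\cos\dist(t,\{\theta,\theta'\})\bigr)\rho(t)\,dt .
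\]
For a sequence $\theta_0<\dots<\theta_n$ with small steps, put $\psi_j=\frac12(\theta_{j-1}+\theta_j)$, $\varphi_j=\frac12(\theta_j-\theta_{j-1})$ and $\Delta_j=x(\theta_j)-x(\theta_{j-1})$. For $0<j<n$,
\begin{equation}\label{eq:crit}
\frac{\partial}{\partial\theta_j}\sum_{i=1}^nG(\theta_{i-1},\theta_i)
=\int_{\psi_j}^{\psi_{j+1}}\sin(\theta_j-t)\rho(t)\,dt
=\det\bigl(\gamma(\psi_{j+1})-\gamma(\psi_j),e(\theta_j)\bigr).
\end{equation}
We call the sequence a \emph{run} if all these derivatives vanish. A run describes a particle that arrives in the direction $\theta_0$, is reflected at $\gamma(\psi_1),\dots,\gamma(\psi_n)$ with angles $\varphi_1,\dots,\varphi_n$, and leaves in the direction $\theta_n$. Its $j$-th chord has length $\int_{\psi_j}^{\psi_{j+1}}\cos(t-\theta_j)\rho\,dt$.

\begin{lemma}\label{lem:H}
Regard $H=G(\theta,\theta')-\Delta^3/24$ as a function of $x=x(\theta)$ and $x'=x(\theta')$, where $\Delta=x'-x$. Uniformly as $\Delta\to0$,
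\[
H=b(\theta)\Delta^5+o(\Delta^5),\qquad \nabla H=O(\Delta^4),\qquad \nabla^2H=O(\Delta^3),\qquad(\partial_x+\partial_{x'})^2H=o(\Delta^3),
\]
where $b=\frac1{1920}\bigl(6f^{-4}f'^2-7f^{-3}f''-f^{-2}\bigr)$.
\end{lemma}

\begin{proof}
Write $\theta=\psi-\varphi$ and $\theta'=\psi+\varphi$. With $\rho$, $f$ and their derivatives evaluated at $\psi$ on the right-hand sides,
\begin{align*}
G&=\int_{-\varphi}^{\varphi}\bigl(1-\cos(\varphi-|s|)\bigr)\rho(\psi+s)\,ds=\tfrac13\rho\varphi^3+\tfrac1{60}(\rho''-\rho)\varphi^5+o(\varphi^5),\\
\Delta&=\int_{-\varphi}^{\varphi}f(\psi+s)\,ds=2f\varphi+\tfrac13f''\varphi^3+o(\varphi^3).
\end{align*}
Since $\rho''=3f^2f''+6ff'^2$, this gives the first formula. Differentiating the two integrals, we find that each of the functions $\Xi=G$ and $\Xi=\Delta^3/24$ satisfies
\[
\partial_\varphi^2\Xi=2\rho\varphi+O(\varphi^3),\qquad
\partial_\psi\partial_\varphi\Xi=\rho'\varphi^2+O(\varphi^3),\qquad
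\partial_\psi^2\Xi=\tfrac13\rho''\varphi^3+o(\varphi^3).
\]
So the second derivatives of $H$ in $(\psi,\varphi)$ are $O(\varphi^3)$, and $\partial_\psi^2H=o(\varphi^3)$. The gradient of $H$ vanishes at $\varphi=0$, hence it is $O(\varphi^4)$. The change of variables to $(x,x')$ is bounded in $C^2$, and $\partial_x+\partial_{x'}=O(1)\partial_\psi+O(\varphi)\partial_\varphi$. The lemma follows.
\end{proof}

If $\varphi_j$ is small, the vanishing of~\eqref{eq:crit} determines $\varphi_{j+1}\asymp\varphi_j$ as a continuous function of $(\theta_{j-1},\theta_j)$. By Lemma~\ref{lem:H} the equation reads $\Delta_j^2-\Delta_{j+1}^2=O(\Delta_j^4)$, so $1/\Delta_{j+1}-1/\Delta_j=O(\Delta_j)$. Hence there is $\varphi_0>0$ such that every run with angles at most $\varphi_0$ satisfies
\begin{equation}\label{eq:drift}
\bigl|1/\Delta_i-1/\Delta_j\bigr|=O(\theta_n-\theta_0)\qquad\text{for all }i,j.
\end{equation}
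By induction, if $\theta_n-\theta_0$ is bounded and the first angle of a run is small enough, then all its angles are comparable to the first.

\begin{lemma}\label{lem:W}
Let $(\theta,\theta')$ range over a compact subset of $\{\theta<\theta'\}$, and put $I=\int_\theta^{\theta'}f$. For large $n$ there is exactly one run with $\theta_0=\theta$, $\theta_n=\theta'$ and all angles at most $\varphi_0$. Its angles are $\asymp1/n$. The function $W_n(\theta,\theta')=\sum_jG(\theta_{j-1},\theta_j)$, evaluated on this run, is $C^2$. Uniformly,
\[
W_n=\frac{I^3}{24n^2}+\frac B{n^4}+o(n^{-4}),\qquad
\nabla W_n=\frac{\nabla(I^3)}{24n^2}+O(n^{-3}),\qquad\nabla^2W_n=O(n^{-2}),
\]
where
\[
B=-\frac{I^4}{1920}\Bigl(\int_\theta^{\theta'}\bigl(f^{-1}+8f^{-3}f'^2\bigr)dt+7\bigl[f'/f^2\bigr]_\theta^{\theta'}\Bigr).
\]
\end{lemma}

\begin{proof}
Start a run at $\theta$ with $\Delta_1\in[I/2n,2I/n]$. By~\eqref{eq:drift}, $\sum_{j\le n}\Delta_j=n\Delta_1(1+O(1/n))$. The intermediate value theorem gives a run ending at $\theta'$. Again by~\eqref{eq:drift}, every run as in the statement has
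\begin{equation}\label{eq:steps}
\Delta_j=I/n+O(n^{-2}).
\end{equation}

Use the variables $x(\theta_j)$, and consider the convex set where all $\Delta_j\in[I/2n,2I/n]$. For a variation $\xi=(\xi_0,\dots,\xi_n)$ put $d_j=\xi_j-\xi_{j-1}$. By Lemma~\ref{lem:H} and the inequality $n^{-3}|\xi_{j-1}d_j|\le n^{-4}\xi_{j-1}^2+n^{-2}d_j^2$, the Hessian of $\sum G$ on this set is
\[
\mathcal H(\xi)=\sum_j\bigl(\tfrac14\Delta_j+O(n^{-2})\bigr)d_j^2+o(n^{-3})\sum_j\xi_j^2 .
\]
Since $\sum\xi_j^2=O(n\xi_0^2+n^2\sum d_j^2)$, there are $c,C>0$ with
\begin{equation}\label{eq:hess}
\frac cn\sum d_j^2-\frac C{n^2}\xi_0^2\le\mathcal H(\xi)\le\frac Cn\sum d_j^2+\frac C{n^2}\xi_0^2 .
\end{equation}
Thus $\sum G$ is strictly convex when the endpoints are fixed. The run is unique, it is the minimum on the convex set, and the implicit function theorem shows that $W_n$ is $C^2$.

The gradient of $W_n$ in the variables $x(\theta),x(\theta')$ is $\frac18(-\Delta_1^2,\Delta_n^2)+O(n^{-4})$, which gives the second formula. Its Hessian is the minimum of $\mathcal H$ over $\xi_1,\dots,\xi_{n-1}$. The lower bound in~\eqref{eq:hess}, and the upper bound applied to an arithmetic progression $\xi$, give the third formula.

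Finally, every sequence satisfying~\eqref{eq:steps} has $\sum H=(I/n)^4\int_\theta^{\theta'}bf\,dt+o(n^{-4})$. Also $\sum\Delta_j^3\ge I^3/n^2$, with equality for equal steps. Since the run is the minimum, the first formula holds with $B=I^4\int bf\,dt$. It remains to substitute $\int f^{-2}f''=[f'/f^2]+2\int f^{-3}f'^2$.
\end{proof}

For an arc whose tangent directions fill $[\alpha,\beta]$, take the run from $\theta_0=\alpha-u$ to $\theta_n=\beta+v$, where $u,v$ are small. We call $u$ and $v$ its \emph{overshoots}. With $\psi_0=\alpha$ and $\psi_{n+1}=\beta$, define
\begin{equation}\label{eq:S}
S_n(u,v)=\sum_{j=0}^n\int_{\psi_j}^{\psi_{j+1}}\bigl(1-\cos(t-\theta_j)\bigr)\rho\,dt=W_n(\alpha-u,\beta+v)-R_-(u)-R_+(v).
\end{equation}
Here $R_+(v)=\int_0^v(1-\cos(v-s))\rho(\beta+s)\,ds$, and $R_-$ is defined likewise with $\rho(\alpha-s)$. These functions do not depend on $n$, and
\[
R_+=O(v^3),\qquad R_+'=\tfrac12\rho(\beta)v^2+O(v^3),\qquad R_+''=O(v),
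\]
with the same estimates for $R_-$. Since the run is critical,
\begin{equation}\label{eq:dS}
\partial_uS_n=\int_\alpha^{\psi_1}\sin(t-\theta_0)\rho\,dt,\qquad
\partial_vS_n=\int_{\psi_n}^\beta\sin(\theta_n-t)\rho\,dt .
\end{equation}

\subsection{Construction of the hybrid periodic orbits}

Let $k\ge1$. List the pieces of $\partial\Omega$ counterclockwise as $E_1,\Gamma_1,\dots,E_k,\Gamma_k$, with cyclic indices. The flat edge $E_i$ has length $a_i$ and direction $\alpha_i$. Put $I_i=\int_{\Gamma_i}f\,dt$ and $A_i=I_i^3/24$, and let $S^i_n$ be the function~\eqref{eq:S} for $\Gamma_i$.

A \emph{hybrid periodic orbit of type} $(\mathbf n,\sigma)$, where $\sigma\in\{\pm1\}^k$, is a closed trajectory that winds once counterclockwise and has $n_i$ collisions on $\Gamma_i$. It has one collision in the interior of $E_i$ if $\sigma_i=1$, and none if $\sigma_i=-1$. Write $\underline n=\min n_i$ and $\overline n=\max n_i$, and define
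\[
\cE(\delta)=\sum_{i=1}^k\Bigl(S^i_{n_i}(\sigma_i\delta_i,\delta_{i+1})+a_i(1-\cos\delta_i)\Bigr).
\]
By Lemma~\ref{lem:W}, $\nabla\cE(0)=O(\underline n^{-2})$ and $\nabla^2\cE=\diag(a_i)+O(|\delta|+\underline n^{-2})$. So for large $\underline n$ the function $\cE$ has exactly one critical point in a fixed small ball about $0$. This point is the minimum on the ball and has size $O(\underline n^{-2})$. The minimal value satisfies
\begin{equation}\label{eq:D}
D(\mathbf n,\sigma):=\min\cE=\sum_i\frac{A_i}{n_i^2}+O(\underline n^{-4}).
\end{equation}
Moreover, $W_n-W_{n+1}\asymp n^{-3}$ uniformly in the endpoints. Hence:
\begin{equation}\label{eq:mono}
\text{raising one or several of the $n_i$ from $n$ to $n+1$ lowers $D$ by an amount $\asymp n^{-3}$.}
\end{equation}

\begin{lemma}\label{lem:hybrid}
\begin{enumerate}
\item[(i)] A hybrid periodic orbit of type $(\mathbf n,\sigma)$ whose angles are all sufficiently small has length $P-D(\mathbf n,\sigma)$.
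\item[(ii)] There is $c_0>0$ such that $P-D(\mathbf n,\sigma)\in\cL(\Omega)$ for every $\sigma$, provided that $\underline n$ is large and $\overline n\le c_0\underline n^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $\delta$, consider the $k$ runs that define $\cE(\delta)$. The run on $\Gamma_{i-1}$ leaves its last collision point $X_i$ in the direction $\alpha_i+\delta_i$. The run on $\Gamma_i$ arrives at its first collision point in the direction $\alpha_i-\sigma_i\delta_i$. Let $X_i'$ be this first point if $\sigma_i=-1$, and its mirror image in the line of $E_i$ if $\sigma_i=1$.

Let $J_i,J_i'$ be the initial and final points of $E_i$, and put $e_i=e(\alpha_i+\delta_i)$. By~\eqref{eq:dS},
\begin{equation}\label{eq:dets}
\det(J_i-X_i,e_i)=\partial_vS^{i-1},\quad
\det(J_i'-J_i,e_i)=a_i\sin\delta_i,\quad
\det(X_i'-J_i',e_i)=\sigma_i\partial_uS^i .
\end{equation}
Adding these gives $\partial\cE/\partial\delta_i=\det(X_i'-X_i,e_i)$. The same computation with inner products shows that $P-\cE$ is the total length of the chords inside the runs plus $\sum_i\langle X_i'-X_i,e_i\rangle$.

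An orbit as in~(i) has large $n_i$ and small $\delta_i$, and its passages along the arcs are the runs of Lemma~\ref{lem:W}. Unfolding across the flat edges shows that $X_i'-X_i$ is a positive multiple of $e_i$. So $\delta$ is the critical point of $\cE$, and~(i) follows.

For~(ii), let $\delta$ be the critical point. Then $X_i'-X_i$ is parallel to $e_i$, and it is close to $a_ie(\alpha_i)$. We have $|\delta|=O(c_0/\overline n)$, while all angles of the runs are $\gtrsim1/\overline n$. If $c_0$ is small, all collision points therefore lie on the original arcs, and both integrals in~\eqref{eq:dS} are positive. For $\sigma_i=1$, \eqref{eq:dets} then shows that $J_i$ and $J_i'$ lie on opposite sides of the line $X_iX_i'$. Since $X_i$ and $X_i'$ lie on opposite sides of the line of $E_i$, the segment $X_iX_i'$ crosses $E_i$. Folding it back gives a collision on $E_i$. We obtain a closed billiard trajectory of length $P-D(\mathbf n,\sigma)$.
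\end{proof}

\subsection{The other periodic orbits}

We first recall Birkhoff's orbits, in a form valid for every convex body $K$. Let $L_q(K)$ be the largest perimeter of the convex hull of $q\ge2$ points of $K$, a segment being counted twice.

\begin{lemma}\label{lem:Lq}
The number $L_q(K)$ belongs to $\cL(K)$, depends continuously on $K$, and tends to the perimeter of $K$ as $q\to\infty$.
\end{lemma}

\begin{proof}
Moving a vertex $x_j$ of a maximal polygon towards $y\in K$ changes the perimeter at the rate $\langle\nu_{j-1}-\nu_j,y-x_j\rangle$. This rate is non-positive for all $y$, which is the reflection law. The other two statements follow from the continuity of the perimeter in the Hausdorff metric.
\end{proof}

\begin{lemma}\label{lem:glancing}
For all $T,\eps>0$ there is $\eps'>0$ with the following property. If a closed trajectory in $\Omega$ has length at most $T$ and one angle less than $\eps'$, then all its angles are less than $\eps$.
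\end{lemma}

\begin{proof}
If a chord makes a small angle with the oriented tangent at its initial point, then it makes a uniformly small angle with the oriented tangent at its final point. Indeed, a limit of chords whose initial angles tend to $0$ is a point or a segment in $\partial\Omega$, and $\partial\Omega$ is $C^1$.

We may assume that $\eps$ is small. While its angles stay below $\eps$, the trajectory moves monotonically around $\partial\Omega$, and each chord is at least $\cos\eps$ times as long as the piece of boundary that it cuts off. It therefore makes a bounded number of turns. So it splits into a bounded number of single chords and of runs with bounded $\theta_n-\theta_0$. Apply the first paragraph to each single chord and the consequence of~\eqref{eq:drift} to each run.
\end{proof}

Fix a small $\eps$, and call a closed trajectory \emph{glancing} if all its angles are less than $\eps$. By the proof above, a glancing trajectory winds $w\ge1$ times and has length at least $wP\cos\eps$. If its length is less than $P$, then $w=1$. For $k\ge1$ it is then, up to orientation, a hybrid periodic orbit to which Lemma~\ref{lem:hybrid}(i) applies. For $k=0$ its length is $P-W_q(\theta,\theta+2\pi)$, where $q$ is the number of collisions and $\theta\in[0,2\pi]$.

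We use the following theorem of Yomdin~\cite{Yom}. \emph{If $F$ is a real $C^r$ function near a closed ball in $\R^d$, then its critical values on that ball can be covered by $O(\eta^{-d/r})$ intervals of length $\eta$, as $\eta\to0$.}

\begin{lemma}\label{lem:sard}
The lengths not exceeding $T$ of the non-glancing closed trajectories in $\Omega$ can be covered by $O(\eta^{-1/2})$ intervals of length $\eta$. For $\Omega=\Omega_*$ they form a finite set.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:glancing}, these trajectories have all angles at least $\eps'$. As $\partial\Omega$ is $C^1$, their sides are bounded below, so their number $q$ of collisions is bounded. Fix $q$, assign a closed arc or edge to each collision, and extend these pieces a little as $C^4$ curves. The corresponding trajectories with angles at least $\eps'$ and length at most $T$ form a compact set of critical points of the length function $F$, a $C^4$ function of $q$ variables.

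For the stadium the pieces extend to circles and lines. Then $F$ is a smooth semialgebraic function on a semialgebraic manifold. Its set of critical values is semialgebraic and null, hence finite.

In general, suppose first that $q\ge3$. The Hessian of $F$ at one of our critical points is cyclic tridiagonal, with off-diagonal entries $\pm\sin\varphi_j\sin\varphi_{j+1}/|x_{j+1}-x_j|\ne0$. A vector in its kernel is thus determined by two consecutive entries. So the corank is at most $2$, which is also true for $q=2$. Choose local coordinates $(y,z)$ with $\dim y\le2$ and $\partial_z^2F$ invertible, and solve $\partial_zF=0$ for a $C^3$ function $z(y)$. The function $F(y,z(y))$ has the same critical values as $F$ locally. It is $C^4$, because its gradient $\partial_yF(y,z(y))$ is $C^3$. Now apply Yomdin's theorem and compactness.
\end{proof}

\begin{corollary}\label{cor:stadium}
The set $\cL(\Omega_*)$ is countable and has no accumulation point in $[0,P_*)$. All but finitely many of its elements below $P_*$ have the form $P_*-D(\mathbf n,\sigma)$, with $\underline n$ as large as we wish.
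\end{corollary}

\begin{proof}
Every closed trajectory is non-glancing for some $\eps$, so Lemma~\ref{lem:sard} gives countability. If $T<P_*\cos\eps$, no trajectory of length at most $T$ is glancing, so there are finitely many such lengths. The last statement follows from Lemmas~\ref{lem:sard} and~\ref{lem:hybrid}(i).
\end{proof}

\section{Clusters in the length spectrum}\label{sec:clusters}

\subsection{Asymptotics along a cluster}

In this subsection $k=2$. Write $D^\sigma(p,n)=D((p,n),\sigma)$. For each of the two arcs, order the arguments of $S^j_n$ so that the $i$-th is the overshoot at $E_i$. Put $\sigma\delta=(\sigma_1\delta_1,\sigma_2\delta_2)$. After changing the signs of some variables,
\begin{equation}\label{eq:D2}
D^\sigma(p,n)=\min_\delta\Bigl(S^1_p(\delta)+S^2_n(\sigma\delta)+\sum_ia_i(1-\cos\delta_i)\Bigr).
\end{equation}
Let $f_{ji}$ be the value of $f$ at the end of $\Gamma_j$ adjacent to $E_i$. Let $f'_{ji}$ be its derivative there, taken in the direction pointing out of the arc. Define
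\begin{gather*}
M_j=\int_{\Gamma_j}\bigl(f^{-1}+8f^{-3}f'^2\bigr)dt,\qquad
Y_j=\sum_i\frac{f'_{ji}}{f_{ji}^2},\qquad Z_j=\sum_i\frac{f_{ji}^2}{a_i},\\
h_{ji}=\frac{I_j^2f_{ji}}8,\qquad \kappa_i=\frac{h_{1i}h_{2i}}{a_i}>0,\qquad
Q=-\frac{I_2^4}{1920}\bigl(M_2+7Y_2+15Z_2\bigr).
\end{gather*}
A star marks the corresponding objects for $\Omega_*$. Thus
\begin{equation}\label{eq:star}
I_*=M_*=\pi,\qquad Y_*=0,\qquad Z_*=\frac2a,\qquad A_*=\frac{\pi^3}{24},\qquad\kappa_*=\frac{\pi^4}{64a},
\end{equation}
and $D_*^\sigma(p,n)=D_*^\sigma(n,p)$.

\begin{proposition}\label{prop:cluster}
There are numbers $g^\sigma(p)=A_1p^{-2}+O(p^{-4})$ and $U^\sigma(p)$ such that, as $p\to\infty$,
\begin{align}
D^\sigma(p,n)&=g^\sigma(p)+O(n^{-2}+p^{-6})&&\text{for }n\ge p,\label{eq:rough}\\
D^\sigma(p,n)&=g^\sigma(p)+\frac{U^\sigma(p)}{n^2}+\frac Q{n^4}+o(p^{-8})&&\text{uniformly for }n\asymp p^2.\label{eq:fine}
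\end{align}
Moreover,
\begin{align}
U^\sigma(p)&=A_2-\frac{\sigma_1\kappa_1+\sigma_2\kappa_2}{p^2}+O(p^{-3}),\label{eq:U1}\\
\frac14\sum_\sigma U^\sigma(p)&=A_2+\frac4{I_2^2p^4}\sum_i\kappa_i^2\Bigl(\frac2{I_2}+\frac{f'_{2i}}{f_{2i}^2}+\frac{f_{2i}^2}{a_i}\Bigr)+o(p^{-4}).\label{eq:U2}
\end{align}
For the stadium, $U_*^\sigma(p)$ depends on $\sigma$ only through $\sigma_1+\sigma_2$.
\end{proposition}

\begin{proof}
Write the function in~\eqref{eq:D2} as $\cF+V$, where $V(\delta)=S_n^2(\sigma\delta)$. Then $\cF$ depends on neither $n$ nor $\sigma$. The minima of $\cF$ and $\cF+V$ are attained in a ball of radius $O(p^{-2})$. On this ball both Hessians are $\diag(a_i)+O(p^{-2})$, and $V=O(n^{-2}+p^{-6})$. Since $\partial_i\cF(0)=h_{1i}p^{-2}+O(p^{-3})$, the minimum point $\bar\delta$ of $\cF$ satisfies
\begin{equation}\label{eq:bar}
\bar\delta_i=-\frac{h_{1i}}{a_ip^2}+O(p^{-3})=-\frac{8\kappa_i}{I_2^2f_{2i}\,p^2}+O(p^{-3}),
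\end{equation}
and $\cF(\bar\delta)=A_1p^{-2}+O(p^{-4})$. Hence~\eqref{eq:rough} holds for any choice of $g^\sigma(p)=\cF(\bar\delta)+O(p^{-6})$.

Let $n\asymp p^2$. Let $A_2(\delta)$ be the value of $I^3/24$ for the second arc with overshoots $\delta$, so that
\begin{equation}\label{eq:A2}
A_2(\delta)=A_2+\frac{I_2^2}8\sum_i\bigl(f_{2i}\delta_i+\tfrac12f'_{2i}\delta_i^2\bigr)+\frac{I_2}8\Bigl(\sum_if_{2i}\delta_i\Bigr)^2+O(|\delta|^3).
\end{equation}
Let $R(\delta)=O(|\delta|^3)$ be the sum of the two terms $R_\pm$ for this arc. Lemma~\ref{lem:W} gives
\begin{align*}
V(\bar\delta)&=\frac{A_2(\sigma\bar\delta)}{n^2}-\frac{I_2^4(M_2+7Y_2)}{1920\,n^4}-R(\sigma\bar\delta)+o(p^{-8}),\\
\partial_iV(\bar\delta)&=\sigma_i\Bigl(\frac{h_{2i}}{n^2}-\frac12f_{2i}^3\bar\delta_i^2\Bigr)+O(p^{-6}).
\end{align*}
In particular $\nabla(\cF+V)(\bar\delta)=\nabla V(\bar\delta)=O(p^{-4})$. By the estimate for the Hessian,
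\[
D^\sigma(p,n)=\cF(\bar\delta)+V(\bar\delta)-\sum_i\frac{(\partial_iV(\bar\delta))^2}{2a_i}+O(p^{-10}).
\]
Expand the squares, and note that $\sum_ih_{2i}^2/(2a_i)=15I_2^4Z_2/1920$. We obtain~\eqref{eq:fine} with
\[
g^\sigma(p)=\cF(\bar\delta)-R(\sigma\bar\delta)-\sum_i\frac{f_{2i}^6\bar\delta_i^4}{8a_i},\qquad
U^\sigma(p)=A_2(\sigma\bar\delta)+\sum_i\frac{I_2^2f_{2i}^4}{16a_i}\bar\delta_i^2 .
\]
Formula~\eqref{eq:U1} follows from~\eqref{eq:bar} and~\eqref{eq:A2}. Averaging over $\sigma$ removes the linear and mixed terms of~\eqref{eq:A2} exactly, so
\[
\frac14\sum_\sigma U^\sigma(p)=A_2+\sum_i\Bigl(\frac{I_2f_{2i}^2}8+\frac{I_2^2f'_{2i}}{16}+\frac{I_2^2f_{2i}^4}{16a_i}\Bigr)\bar\delta_i^2+O(p^{-6}).
\]
Inserting~\eqref{eq:bar} gives~\eqref{eq:U2}. For the stadium, $\bar\delta_1=\bar\delta_2$ by symmetry, which proves the last statement.
\end{proof}

\subsection{Recognizing the clusters of the stadium}

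Let $\cD_*=\{P_*-\ell:\ell\in\cL(\Omega_*),\ \ell<P_*\}$. The next lemma says that $\cD_*$ is crowded only near the numbers $A_*/p'^2$, $p'\in\Z$.

\begin{lemma}\label{lem:window}
Fix $c,C>0$ and let $p$ be large. Suppose that $\mathcal X\subset\cD_*\cap[C^{-1}p^{-2},Cp^{-2}]$ has at least $cp^2$ elements and diameter at most $Cp^{-4}$. Then there is an integer $p'>0$ such that $\mathcal X$ lies within $O(p^{-4})$ of $A_*/p'^2$. Moreover, at least half of the elements of $\mathcal X$ have the form $D_*^{\sigma'}(p',n')$ with $n'\ge cp^2/8$.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:stadium} and~\eqref{eq:D}, each element of $\mathcal X$ can be written as
\[
D_*^{\sigma'}(p',n')=A_*(p'^{-2}+n'^{-2})+O(p^{-4}),\qquad n'\ge p'\asymp p .
\]
The numbers $p'^{-2}$ with $p'\asymp p$ are $\gtrsim p^{-3}$ apart. So for each pair $(n',\sigma')$ at most one $p'$ occurs. There are four choices of $\sigma'$, hence at most $cp^2/2$ elements have $n'<cp^2/8$. For the others, $A_*/p'^2$ is within $O(p^{-4})$ of $\mathcal X$, and this determines $p'$.
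\end{proof}

From now until the end of Section~\ref{sec:determination}, $\Omega$ satisfies the hypothesis of Theorem~\ref{thm:A}. In particular, for all small $d>0$,
\begin{equation}\label{eq:iso}
P_*-d\in\cL(\Omega)\iff d\in\cD_* .
\end{equation}

\begin{proposition}\label{prop:two}
We have $P=P_*$ and $k=2$.
\end{proposition}

\begin{proof}
The lengths $L_q(\Omega)<P$ accumulate at $P$. By Corollary~\ref{cor:stadium}, this implies $P\ge P_*$.

Fix $\sigma$. For large $p$, consider the set
\[
\mathcal X_p=\bigl\{D_*^\sigma(p',n):p\le p'\le2p,\ 3p^{3/2}\le n\le4p^{3/2}\bigr\}.
\]
It is contained in $\cD_*$ by Lemma~\ref{lem:hybrid}(ii). Distinct values of $p'^{-2}$ differ by at least $p^{-3}/4$, whereas $n^{-2}\le p^{-3}/9$. By~\eqref{eq:D} and~\eqref{eq:mono}, the set $\mathcal X_p$ therefore consists of $\asymp p^{5/2}$ numbers, of size $\asymp p^{-2}$ and at mutual distances $\gtrsim p^{-9/2}$.

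By~\eqref{eq:iso}, each $d\in\mathcal X_p$ gives a length $P_*-d$ of $\Omega$. Lemma~\ref{lem:sard} with $\eta=p^{-9/2}$ shows that only $O(p^{9/4})$ of these lengths belong to non-glancing trajectories. As $9/4<5/2$, we conclude that $\asymp p^{5/2}$ of them belong to glancing ones. If $P>P_*$ and $\eps$ is chosen with $P\cos\eps>P_*$, there is no glancing trajectory this short. Hence $P=P_*$.

Suppose that $k\le1$. By Lemma~\ref{lem:W} or by~\eqref{eq:D}, the glancing lengths below $P$ have the form $P-Aq^{-2}+O(q^{-4})$, where $A>0$ is a constant and $q$ is a large integer. Those at distance $\asymp p^{-2}$ from $P$ lie in $O(p)$ intervals of length $O(p^{-4})$. These intervals account for only $O(p^{3/2})$ elements of $\mathcal X_p$, a contradiction.

Suppose that $k\ge3$. Fix $\sigma$ and an integer $m\in[p,2p]$. Consider the types with
\[
n_1=p,\qquad n_2=m,\qquad n_3=\dots=n_k\in[c_0p^2/2,\,c_0p^2].
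\]
By Lemma~\ref{lem:hybrid}(ii), \eqref{eq:iso}, \eqref{eq:D} and~\eqref{eq:mono}, they give $\asymp p^2$ distinct elements of $\cD_*$ within $O(p^{-4})$ of $A_1p^{-2}+A_2m^{-2}$. By Lemma~\ref{lem:window}, the number
\[
\phi(p,m)=A_*^{1/2}\bigl(A_1p^{-2}+A_2m^{-2}\bigr)^{-1/2}
\]
is within $O(1/p)$ of an integer. So is $\phi(p,m+1)-\phi(p,m)$ for $m<2p$. As $p\to\infty$ and $m/p\to s\in(1,2)$, this difference tends to $A_*^{1/2}A_2(A_1s^2+A_2)^{-3/2}$. This function of $s$ is continuous and strictly decreasing, so it cannot take only integer values.
\end{proof}

\subsection{Matching the clusters}

\begin{proposition}\label{prop:match}
The numbers $m_j=(A_*/A_j)^{1/2}$, $j=1,2$, are integers, and $Q=m_2^{-4}Q_*$. For each $\sigma$ and each large $p$ there is $\sigma'=\sigma'(\sigma,p)$ such that
\begin{equation}\label{eq:match}
U^\sigma(p)=m_2^{-2}\,U_*^{\sigma'}(m_1p)+o(p^{-4}).
\end{equation}
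\end{proposition}

\begin{proof}
Fix $\sigma$ and put $N=p^2$. The numbers $d_n=D^\sigma(p,n)$ with $c_0N/2\le n\le c_0N$ belong to $\cD_*$. They lie within $O(p^{-4})$ of $A_1p^{-2}$, and $d_n-d_{n+1}\asymp N^{-3}$. The integer $p'$ of Lemma~\ref{lem:window} thus satisfies $p'=m_1p+O(1/p)$. Applying this to $p$ and $p+1$, we see that $m_1$ is an integer and that $p'=m_1p$ for large $p$. Exchanging the two arcs shows that $m_2$ is an integer.

For at least half of the values of $n$, we have $d_n=D_*^{\sigma'}(p',n')$ with $n'\gtrsim N$. If $n'>\lambda N$, then by~\eqref{eq:rough} the number $d_n$ is within $O(\lambda^{-2}N^{-2}+N^{-3})$ of one of the four numbers $g_*^{\sigma'}(p')$. This happens for only $O(\lambda^{-2}N+1)$ values of $n$. Fix $\lambda$ large. Then there are a single $\sigma'$ and a set $\mathcal N$ of $\asymp N$ values of $n$ for which $d_n=D_*^{\sigma'}(p',n')$ with $n'\asymp N$.

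Put $U=U^\sigma(p)$, $U_*=U_*^{\sigma'}(p')$ and $g=g^\sigma(p)-g_*^{\sigma'}(p')$. By~\eqref{eq:U1}, $U_*/U=m_2^2+O(1/N)$. By~\eqref{eq:fine},
\begin{equation}\label{eq:nn}
g+\frac U{n^2}+\frac Q{n^4}=\frac{U_*}{n'^2}+\frac{Q_*}{n'^4}+o(N^{-4})\qquad(n\in\mathcal N).
\end{equation}
We show that $n'=m_2n$ on a large part of $\mathcal N$.

By~\eqref{eq:nn}, $g=O(N^{-2})$, and $U+gn^2\asymp1$ on $\mathcal N$, hence on its convex hull. Moreover,
\[
n'=\Phi(n)+O(1/N),\qquad\text{where }\Phi(n)=n\,U_*^{1/2}(U+gn^2)^{-1/2}.
\]
On the convex hull of $\mathcal N$ we have
\[
\Phi'(n)=U_*^{1/2}U(U+gn^2)^{-3/2}\asymp1,\qquad\Phi''(n)=O(1/N).
\]
Since $\mathcal N$ has positive density, $\asymp N$ of its elements $n$ are followed by another element $\tilde n$ at bounded distance. For these,
\[
\Phi'(n)=\frac{\tilde n'-n'}{\tilde n-n}+O(1/N).
\]
The fraction is bounded and has bounded denominator, so it takes boundedly many values. Hence there are two points at distance $\asymp N$ where the values of $\Phi'$ differ by $O(1/N)$. By the formula for $\Phi'$, this means that $gN^2=O(1/N)$. It follows that $\Phi(n)=m_2n+O(1)$.

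The integer $j=n'-m_2n$ is therefore bounded, so it is constant on $\asymp N$ elements of $\mathcal N$. Choose three of them, $Nt_1,Nt_2,Nt_3$, at mutual distances $\asymp N$. The generalized Vandermonde matrices with rows $(1,t_i^{-2},t_i^{-3})$ and with rows $(1,t_i^{-2},t_i^{-4})$ have uniformly bounded inverses. At the three chosen points, \eqref{eq:nn} gives
\[
g+\frac{U-m_2^{-2}U_*}{n^2}+\frac{2j\,m_2^{-3}U_*}{n^3}=O(N^{-4}).
\]
Hence $j=O(1/N)$, that is, $j=0$ for large $p$. At the same three points, \eqref{eq:nn} now reads
\[
g+\frac{U-m_2^{-2}U_*}{n^2}+\frac{Q-m_2^{-4}Q_*}{n^4}=o(N^{-4}).
\]
Therefore $U-m_2^{-2}U_*=o(N^{-2})$, which is~\eqref{eq:match}. Also $Q-m_2^{-4}Q_*=o(1)$, and this number does not depend on $p$.
\end{proof}

\section{Determination of the stadium}\label{sec:determination}

The coefficient $Q$ contains the Marvizi--Melrose integral $M_2$, but also the junction term $Y_2$, which has no sign. The orbits that bounce on the flat edges allow us to eliminate $Y_2$.

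\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Proposition~\ref{prop:two}, $\Omega$ has two flat edges. By Proposition~\ref{prop:match},
\begin{equation}\label{eq:I}
I_j^3=\pi^3/m_j^2\qquad\text{with integers }m_j\ge1 .
\end{equation}
Put $\kappa=\kappa_*/(m_1m_2)^2$. Comparing~\eqref{eq:match} with~\eqref{eq:U1} gives, for large $p$,
\[
\sigma_1\kappa_1+\sigma_2\kappa_2=(\sigma_1'+\sigma_2')\,\kappa .
\]
For $\sigma=\pm(1,1)$, the positivity of the $\kappa_i$ forces $\sigma'=\sigma$ and $\kappa_1+\kappa_2=2\kappa$. For $\sigma=\pm(1,-1)$, the inequality $|\kappa_1-\kappa_2|<2\kappa$ then forces $\sigma_1'+\sigma_2'=0$. Thus $\kappa_1=\kappa_2=\kappa$, and $\sigma_1'+\sigma_2'=\sigma_1+\sigma_2$ in all cases. By~\eqref{eq:star} and~\eqref{eq:I}, the equality $\kappa_i=\kappa$ reads
\begin{equation}\label{eq:ff}
\frac{f_{1i}f_{2i}}{a_i}=\frac{I_1I_2}{\pi^2a}\qquad(i=1,2).
\end{equation}

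By the last statement of Proposition~\ref{prop:cluster}, we may take $\sigma'=\sigma$ in~\eqref{eq:match}. Average over $\sigma$ and use~\eqref{eq:U2} on both sides:
\[
\frac{\kappa^2}{I_2^2}\Bigl(\frac4{I_2}+Y_2+Z_2\Bigr)=\frac{\kappa_*^2}{m_1^4m_2^2\,\pi^2}\Bigl(\frac4\pi+\frac2a\Bigr).
\]
Since $m_2^2I_2^2/\pi^2=\pi/I_2$, this simplifies to the first identity below for $j=2$. The equality $Q=m_2^{-4}Q_*$ is the second. Exchanging the arcs gives both for $j=1$:
\[
I_j(Y_j+Z_j)=\frac{2\pi}a,\qquad m_j^2I_j\bigl(M_j+7Y_j+15Z_j\bigr)=\pi^2+\frac{30\pi}a .
\]
Eliminating $Y_j$ and summing over $j$, we obtain
\begin{equation}\label{eq:final}
\sum_jm_j^2I_jM_j+\frac{14\pi}a\sum_jm_j^2+8\sum_jm_j^2I_jZ_j=2\pi^2+\frac{60\pi}a .
\end{equation}

We bound the three terms from below. Let $\omega_j$ be the total turning of $\Gamma_j$, so that $\omega_1+\omega_2=2\pi$. By the Cauchy--Schwarz inequality,
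\[
I_jM_j\ge\int_{\Gamma_j}f\,dt\int_{\Gamma_j}f^{-1}dt\ge\omega_j^2,
\]
with equality only if $f$ is constant on $\Gamma_j$. So the first term is at least $\omega_1^2+\omega_2^2\ge2\pi^2$. The second term is at least $28\pi/a$. For the third, the Cauchy--Schwarz inequality, \eqref{eq:ff} and~\eqref{eq:I} give
\[
\prod_jm_j^2I_jZ_j\ge m_1^2m_2^2I_1I_2\Bigl(\sum_i\frac{f_{1i}f_{2i}}{a_i}\Bigr)^2=\frac{4\pi^2}{a^2}.
\]
Hence the third term is at least $32\pi/a$.

These three bounds add up to the right-hand side of~\eqref{eq:final}, so all of them are equalities. Therefore $m_j=1$, $\omega_j=\pi$, and $f$ is constant on each arc. By~\eqref{eq:I} the constant is $1$, and by~\eqref{eq:ff} we have $a_1=a_2=a$. Thus $\partial\Omega$ consists of two unit semicircles and two edges of length $a$.
\end{proof}

\section{Rigidity among convex bodies}\label{sec:rigidity}

In this section $\{K_\tau\}$ is as in Theorem~\ref{thm:B}. From the preceding sections we need only Lemma~\ref{lem:Lq} and two consequences of Corollary~\ref{cor:stadium}: the set $\cL(\Omega_*)$ is countable, and $4$ is an isolated point of it.

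\subsection{A minimax value of the dual action}

Let $h_K(z)=\max_{x\in K}\langle x,z\rangle$ be the support function of a convex body $K$. Let $q$ be a multiple of $4$. On the torus of cyclic sequences $\nu=(\nu_1,\dots,\nu_q)$ of unit vectors, define
\[
\cA_K(\nu)=\sum_jh_K(\nu_{j-1}-\nu_j).
\]
This function does not change when $K$ is translated.

Let $\cT$ be the triangle $\{(u,v):-1\le v\le u\le1\}$. Define a map $\phi_0$ from $\cT$ to the torus by
\[
\phi_0(u,v)_j=\Bigl(\xi_j,\,(-1)^j\sqrt{1-\xi_j^2}\Bigr),\qquad
\xi_j=\begin{cases}u,&1\le j\le q/2,\\ v,&q/2<j\le q.\end{cases}
\]
Set
\[
\Lambda_q(K)=\inf_\phi\,\max_{\cT}\,\cA_K\circ\phi,
\]
where $\phi$ ranges over the continuous maps from $\cT$ to the torus that agree with $\phi_0$ on $\partial\cT$. Since $h_K$ depends continuously on $K$, so does $\Lambda_q(K)$.

\begin{lemma}\label{lem:minimax}
If $\Lambda_q(K)>\max_{\partial\cT}\cA_K\circ\phi_0$, then $\Lambda_q(K)\in\cL(K)$.
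\end{lemma}

\begin{proof}
Note that $\cA_K\ge0$, since we may assume $0\in K$. So $\Lambda_q(K)>0$.

Let $h_\eps$ be a mollification of $h_K$. It is smooth and convex, $\nabla h_\eps$ takes values in $K$, and $|h_\eps-h_K|=O(\eps)$. By convexity,
\[
\langle\nabla h_\eps(z),z\rangle\ge h_\eps(z)-h_\eps(0)=h_K(z)-O(\eps).
\]
Replace $h_K$ by $h_\eps$ in the definitions of $\cA_K$ and $\Lambda_q$. For small $\eps$, the minimax value still exceeds the maximum on $\partial\cT$. It is therefore a critical value, for otherwise the negative gradient flow, cut off near that level, would lower it. At a corresponding critical point, the points $x_j=\nabla h_\eps(\nu_{j-1}-\nu_j)$ satisfy $x_{j+1}-x_j\parallel\nu_j$.

Let $\eps\to0$ along a subsequence. We obtain unit vectors $\nu_j$, points $x_j\in K$ and real numbers $t_j$ with
\[
\langle x_j,\nu_{j-1}-\nu_j\rangle=h_K(\nu_{j-1}-\nu_j),\qquad x_{j+1}-x_j=t_j\nu_j,\qquad\sum_jt_j=\cA_K(\nu)=\Lambda_q(K).
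\]
The $\nu_j$ are not all equal, as $\Lambda_q(K)>0$. Whenever $\nu_{j-1}=\nu_j$, delete $x_j$ and merge the two sides. After this, each $\nu_{j-1}-\nu_j$ is a non-zero outward normal at $x_j$. The inequality $\langle x_{j+1}-x_j,\nu_{j-1}-\nu_j\rangle\le0$ then gives $t_j\ge0$.

If $t_j=0$, delete $\nu_j$ and merge $x_j$ with $x_{j+1}$. The vector $\nu_{j-1}-\nu_{j+1}$ is a sum of two non-zero outward normals at this point. It is thus an outward normal, and it is non-zero because $K$ has interior points. After finitely many steps we have a closed billiard trajectory of length $\Lambda_q(K)$.
\end{proof}

\begin{lemma}\label{lem:bounds}
Let $K$ have vertical width $2$, and let $\ell\ge0$ be the length of its intersection with the upper horizontal supporting line.
\begin{enumerate}
\item[(i)] We have $\max_{\partial\cT}\cA_K\circ\phi_0=2q$ once $q$ is large in terms of the diameter of $K$.
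\item[(ii)] As $q\to\infty$, we have $\Lambda_q(K)\le2q+(\ell^2+o(1))/q$.
\item[(iii)] As $q\to\infty$, we have $\Lambda_q(\Omega_*)\ge2q+(a^2-o(1))/q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Translate $K$ so that it contains the origin and has the supporting lines $y=\pm1$. Put $d=u-v$ and $s=\sqrt{1-u^2}+\sqrt{1-v^2}$. Since $q/2$ is even, the two terms of $\cA_K\circ\phi_0$ in which $\xi_j$ changes are $h_K(\pm d,s)$. Hence
\[
\cA_K(\phi_0(u,v))=qs+\chi,\qquad\chi=h_K(d,s)+h_K(-d,s)-2s .
\]
We have $\chi=O(d)$, with a constant controlled by the diameter, and $\chi=(\ell+o(1))d$ as $d/s\to0$.

On the side $u=v$ of $\cT$ we have $\chi=0$ and the maximum is $2q$. On the other two sides $s\le1$. This proves~(i).

For~(ii), use $qs\le2q-\frac q2(u^2+v^2)$. At the points where $\cA_K\circ\phi_0\ge2q$, this bound forces $u,v=O(1/q)$. At these points,
\[
\cA_K\circ\phi_0\le2q-\tfrac14qd^2+(\ell+o(1))d\le2q+(\ell^2+o(1))/q .
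\]

For~(iii), write an arbitrary point of the torus as $\nu_j=(\xi_j,(-1)^j\eta_j)$, and put
\[
\Psi(\nu)=\Bigl(\sum_j\xi_j,\ 2\sum_j(1-\eta_j)\Bigr).
\]
Then $\Psi(\phi_0(u,v))=(q(u+v)/2,\,q(2-s))$. The loop $\Psi\circ\phi_0|_{\partial\cT}$ meets the vertical axis exactly twice, crossing it at $(0,0)$ and at $(0,2q)$. For large $q$ it therefore winds around $(0,a^2/q)$. So the image of every admissible $\phi$ contains a point $\nu$ with $\Psi(\nu)=(0,a^2/q)$.

At this point $\eta_j\ge1-a^2/(2q)$ for all $j$, so
\[
\sum_j\xi_j^2=\sum_j(1-\eta_j)(1+\eta_j)\ge\frac{a^2}q\Bigl(1-\frac{a^2}{4q}\Bigr).
\]
Let $o_\xi=\max\xi_j-\min\xi_j$. As the $\xi_j$ have mean zero, $\sum\xi_j^2\le qo_\xi^2/4$. Hence $o_\xi\ge(2a-o(1))/q$. Finally, $h_{\Omega_*}(z)=|z|+\frac a2|z_1|$, so
\[
\cA_{\Omega_*}(\nu)\ge2\sum_j\eta_j+a\,o_\xi\ge2q-\frac{a^2}q+\frac{2a^2-o(1)}q .\qedhere
\]
\end{proof}

\subsection{Persistence of the flat edges}

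\begin{proposition}\label{prop:flats}
For all small $|\tau|$, the boundary of $K_\tau$ contains two segments of length $a$ that lie on distinct parallel supporting lines.
\end{proposition}

\begin{proof}
Let $w_\tau(\alpha)$ be the width of $K_\tau$ in the direction that makes the angle $\alpha$ with the vertical. Then $w_0(\alpha)=2+a|\sin\alpha|$.

The one-sided derivatives of $w_\tau$ at $\alpha$ are the extreme transversal components of the chords that join the two supporting lines. At a local extremum, one of these chords is thus perpendicular to both lines, and $2w_\tau(\alpha)\in\cL(K_\tau)\subseteq\cL(\Omega_*)$.

Since $4$ is isolated in $\cL(\Omega_*)$, we can choose $\alpha_0>0$ and then $\tau_0>0$ with the following property. For $|\tau|\le\tau_0$, the minimum of $w_\tau$ on $[-\alpha_0,\alpha_0]$ is attained in the interior, and every interior local extremum has the value $2$. The set where $w_\tau=2$ in this interval is then a non-empty closed interval, because the maximum between two of its points is also $2$. Consequently the set
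\[
X=\{(\tau,\alpha):|\tau|\le\tau_0,\ |\alpha|\le\alpha_0,\ w_\tau(\alpha)=2\}
\]
is compact, and it projects onto $[-\tau_0,\tau_0]$ with connected fibres. So $X$ is connected. It contains $(0,0)$.

For $(\tau,\alpha)\in X$, let $K$ be the body $K_\tau$ rotated so that the direction $\alpha$ becomes vertical. By Lemmas~\ref{lem:minimax} and~\ref{lem:bounds}(i), for large $q$ the number $\Lambda_q(K)$ lies in the countable set $\{2q\}\cup\cL(\Omega_*)$. It is a continuous function on $X$, hence it equals $\Lambda_q(\Omega_*)$. Letting $q\to\infty$ in parts~(ii) and~(iii) of Lemma~\ref{lem:bounds}, we find that the upper face of $K$ has length at least $a$. The same argument, applied to the mirror images of the bodies $K$ in the horizontal axis, treats the lower face.
\end{proof}

\subsection{Circularity of the arcs}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The set of $\tau$ for which $K_\tau$ is isometric to $\Omega_*$ is closed and contains $0$. We show that it contains a neighbourhood of $0$. The same argument applies at each of its points, so this proves the theorem.

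Let $|\tau|$ be small. Let $K$ be $K_\tau$, rotated so that the segments of Proposition~\ref{prop:flats} are horizontal. By Lemma~\ref{lem:Lq} and the countability of $\cL(\Omega_*)$, we have $L_q(K)=L_q(\Omega_*)$ for every $q$. In particular $K$ has perimeter $P_*$.

The stadium is the Minkowski sum of the unit disc and a segment of length $a$. The perimeter is monotone and additive under Minkowski sums, so $L_q(\Omega_*)\le2q\sin(\pi/q)+2a$. Therefore
\begin{equation}\label{eq:lower}
\liminf_{q\to\infty}q^2\bigl(P_*-L_q(K)\bigr)\ge\frac{\pi^3}3 .
\end{equation}

Let $\mu_K$ be the image of arclength on $\partial K$ under the direction of the oriented tangent. This measure on $\R/2\pi\Z$ determines $K$ up to translation. By Proposition~\ref{prop:flats}, it has atoms of mass at least $a$ at $0$ and at $\pi$. Removing mass $a$ from each leaves a positive measure $\mu$ of total mass $2\pi$. We must show that $\mu$ is Lebesgue measure.

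Let $\Theta=\{\theta_j\}$ be a cyclically ordered set of at most $q$ directions, with small gaps. Choose $x_j\in\partial K$ with a supporting line of direction $\frac12(\theta_{j-1}+\theta_j)$. Summing the inequalities $|x_{j+1}-x_j|\ge\langle x_{j+1}-x_j,e(\theta_j)\rangle$ gives
\begin{equation}\label{eq:upper}
P_*-L_q(K)\le\int\bigl(1-\cos\dist(t,\Theta)\bigr)\,d\mu_K(t).
\end{equation}

Let $\lambda$ be a positive continuous probability density on the circle. Its primitive is a diffeomorphism from $\R/2\pi\Z$ to $\R/\Z$. Let $\Theta$ consist of $0$, $\pi$, and the preimage of a uniformly random translate of the set of $q-2$ equally spaced points. The two removed atoms contribute nothing to~\eqref{eq:upper}. Uniformly in $t$, the expectation of the integrand is at most $(1+o(1))/(24q^2\lambda(t)^2)$. Together with~\eqref{eq:lower}, this yields
\[
\int\lambda^{-2}\,d\mu\ge8\pi^3 .
\]
Equality holds for $\lambda=1/(2\pi)$. Take $\lambda=(1+\eps\zeta)/(2\pi)$, where $\zeta$ is continuous with mean zero, and differentiate at $\eps=0$. We get $\int\zeta\,d\mu=0$ for every such $\zeta$. Hence $\mu$ is Lebesgue measure, $\mu_K=\mu_{\Omega_*}$, and $K$ is a translate of $\Omega_*$.
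\end{proof}

\end{document}
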